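\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Gl}{\operatorname{GL}}
\newcommand{\Sl}{\operatorname{SL}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\MM}{\mathcal M}
\newcommand{\XX}{\mathcal X}
\newcommand{\VV}{\mathcal V}
\newcommand{\bG}{\mathbf G}
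\newcommand{\bP}{\mathbf P}
\newcommand{\bU}{\mathbf U}

\begin{document}

\title[Quiver varieties and cluster coordinates]{Multiplicative quiver varieties, cluster coordinates and a Euclidean algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the global geometry of smooth multiplicative quiver varieties for an arbitrary quiver. Such a variety is shown to decompose into coisotropic strata, each of which fibres, with contractible fibres, over the twisted character variety of a closed surface. The ranks of these character varieties divide the dimension vector. When the dimension vector is indivisible, and in particular for all framed quivers, every component contains an open torus with log-canonical Darboux coordinates and is a cluster variety. For arbitrary dimension vectors, the cohomology is of Hodge--Tate type and satisfies the curious hard Lefschetz theorem. The results apply to generic character varieties of punctured surfaces with no regularity assumption on the monodromy. These turn out to be rational whenever the multiplicities of the eigenvalues are coprime.
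\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Multiplicative quiver varieties were introduced by Crawley-Boevey and Shaw \cite{CBS} in their work on the Deligne--Simpson problem, and Van den Bergh \cite{VdB1,VdB2} showed that they arise by quasi-Hamiltonian reduction. They include the character varieties of punctured Riemann surfaces, as well as the completed phase spaces of many integrable systems. For framed cyclic quivers, Chalykh and Fairon \cite{CF} constructed local log-canonical Darboux coordinates by diagonalising one of the matrices, and so identified the natural Hamiltonians with generalised Ruijsenaars--Schneider models. This raises two basic questions. Do log-canonical coordinates exist for every quiver? And how much of the rich geometry of character varieties survives when the quiver is not star-shaped?

Let us recall what is known. Fock and Goncharov \cite{FG} constructed cluster coordinates for local systems with a full flag at every puncture. Mellit \cite{Me} needs only one puncture with regular semisimple monodromy. Under this assumption he decomposes a vector bundle over the character variety into products of tori and affine spaces, see also \cite{Su}. Using Springer theory, he deduces for all generic character varieties the curious hard Lefschetz property conjectured in \cite{HRV,HLV1}; another proof follows from the $P=W$ theorem \cite{HMMS}. These arguments give no coordinates when all the monodromies have repeated eigenvalues. Cluster structures are also known for braid varieties \cite{CGGLSS} and, in type $A$, can be approached through Coulomb branches \cite{SS}. For general quivers much less is available. The local structure was determined by Kaplan and Schedler \cite{KS}, and McGerty and Nevins \cite{MN} found generators of the pure part of the cohomology. The whole weight filtration was studied by Dancso, McBreen and Shende \cite{DMS} when all dimensions equal one.

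Our main result is a structure theorem valid for any quiver and any dimension vector $\alpha$ (Theorem \ref{main}). It says that a smooth multiplicative quiver variety $\MM$ is a finite union of coisotropic strata, and that the symplectic reduction of each stratum is the twisted character variety of a \emph{closed} surface, of some rank $h$ dividing all the $\alpha_i$. The reduction maps have contractible fibres, and on an open stratum the reduction map is an isomorphism. This is a multiplicative and symplectic counterpart of Schofield's theorem \cite{Sc} that moduli of quiver representations are birational to moduli of matrices up to conjugacy, and of the theorem of King and Schofield \cite{KiS} on vector bundles. Unlike those results, it describes the whole variety and not only an open subset.

The theorem answers the first question for all indivisible $\alpha$, hence for all framed quivers. In this case $h=1$, so each component of $\MM$ contains an open torus on which the symplectic form is log-canonical. Moreover, this torus and finitely many of its mutations cover the component up to codimension two (Theorem \ref{cluster}). Thus the components are rational, and they are cluster varieties in the geometric sense of Gross, Hacking and Keel \cite{GHK,HK}. Rationality persists for the moduli of simple modules at arbitrary parameters (Proposition \ref{anyq}). As for the second question, we show that for every $\alpha$ the cohomology of $\MM$ is of Hodge--Tate type and satisfies the curious hard Lefschetz theorem (Theorem \ref{chl}). To our knowledge, the structure theorem and the rationality are new already for character varieties without a regular puncture (Corollary \ref{char}).

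The proof is a kind of Euclidean algorithm. We rewrite the defining relations as a cyclic sequence of elementary moves on flags in several vector spaces. Whenever one of the spaces carries a nontrivial flag, we cut it into a subspace and a quotient. The key observation is that, up to affine bundles, the result is again a sequence of elementary moves. When no flags are left, the moves describe a local system on a branched cover of the sphere. Recording the position of all flags relative to a fixed one is the idea behind Deodhar's decomposition \cite{Deo} and Mellit's cells, and the passage from strata to the Lefschetz property is taken from \cite{Me}. What is new is a class of problems that is closed under cutting along a \emph{partial} flag, so that the procedure can be iterated. The symplectic form is controlled by showing that it comes from $K_2$, as in \cite{FG}.

The paper is organised as follows. Section \ref{prel} fixes the setting and collects the facts we need about character varieties and logarithmic forms. In Section \ref{moves} we introduce the moves and describe the algorithm. Section \ref{quivers} applies it to quivers and constructs the coordinates. In Section \ref{final} we turn to cohomology, character varieties and the Calogero--Moser spaces of \cite{CF}. Two appendices contain the calculations.

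\section{Preliminaries}\label{prel}

We work over $\CC$, and all varieties are reduced. An \emph{affine bundle} is a locally trivial fibration whose fibre is an affine space. A \emph{tower} of rank $n$ is a composition of affine bundles whose ranks add up to $n$. By a \emph{stratification} we mean a finite partition into locally closed subsets which can be ordered so that every initial union is closed. Partitions defined by successive rank conditions have this property.

\subsection{Multiplicative quiver varieties}\label{mqv}
We follow the conventions of \cite[Section 2]{CF}. Let $Q$ be a quiver with vertex set $I$ and double $\bar Q$. Put $\epsilon(a)=1$ and $\epsilon(a^*)=-1$ for $a\in Q$. Order $\bar Q$ so that $a^*$ comes directly after $a$; by \cite[Theorem 1.4]{CBS} the ordering does not affect the isomorphism class of the algebra $\Lambda^q$ below.

Fix $q\in(\CC^\times)^I$ and $\alpha\in\N^I$ with all $\alpha_i>0$, and let $\VV_i=\CC^{\alpha_i}$. A point of $\Rep(\Lambda^q,\alpha)$ is a collection of maps $X_a:\VV_{h(a)}\to\VV_{t(a)}$, $a\in\bar Q$, such that all $1+X_aX_{a^*}$ are invertible and
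\begin{equation}\label{rel}
\prod_{a\in\bar Q,\ t(a)=i}g_a=q_i\quad(i\in I)\,,\qquad g_a:=(1+X_aX_{a^*})^{\epsilon(a)}\,.
\end{equation}
It is convenient to fix also a subset $S\subset Q$, possibly empty. Let $R\subset\Rep(\Lambda^q,\alpha)$ be the affine open subset on which $X_a$ is invertible for all $a\in S$. Except in Proposition \ref{anyq}, we assume that
\begin{equation}\label{ass}
\text{$R$ is non-empty and all its points are simple modules.}
\end{equation}
Simplicity holds for generic $q$ subject to $\prod_i q_i^{\alpha_i}=1$. It also holds for any framed quiver with regular parameters \cite[Proposition 2.9]{CF}, in which case $\alpha$ is indivisible because $\alpha_\infty=1$. Under \eqref{ass}, $R$ is a principal bundle for $G(\alpha)=\prod_i\Gl_{\alpha_i}/\CC^\times$ over a smooth affine variety $\MM$ of pure dimension
\[
d=2+2\sum_{a\in Q}\alpha_{t(a)}\alpha_{h(a)}-2\sum_{i\in I}\alpha_i^2\,,
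\]
see \cite[Theorem 1.10]{CBS}.

For invertible matrix-valued functions put
\[
(g\,|\,g')=\tr(g^{-1}dg\wedge dg'\,g'^{-1})\,,\qquad (g_1|\cdots|g_k)=\sum_{l=2}^k(g_1\cdots g_{l-1}\,|\,g_l)\,.
\]
The quasi-Hamiltonian $2$-form of \cite{VdB2} and \cite[Section 3]{Y} is
\begin{equation}\label{form}
\varpi=\frac12\sum_{a\in\bar Q}\epsilon(a)\tr\big((1+X_aX_{a^*})^{-1}dX_a\wedge dX_{a^*}\big)+\frac12\sum_{i\in I}(g_{a_1}|\cdots|g_{a_k})\,,
\end{equation}
where $a_1<\dots<a_k$ are the arrows with tail $i$. For any $q$ it descends to a symplectic form $\omega$ on the smooth variety of simple modules, and in particular on $\MM$.

\subsection{Logarithmic forms}
A regular form on a smooth variety $Y$ is \emph{logarithmic} if it has logarithmic poles on some, and then on every, normal crossing compactification. Logarithmic forms pull back to logarithmic forms. By \cite[Section 3.2]{De} they are closed, and the logarithmic $p$-forms map isomorphically onto $F^pH^p(Y,\CC)$. In particular, a morphism of smooth varieties that is a homotopy equivalence induces a bijection on logarithmic forms. On a torus, the logarithmic forms are the invariant ones.

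\begin{prop}\label{log}
Let $q$ be arbitrary and let $Y$ be a smooth irreducible variety with a morphism to $\Rep(\Lambda^q,\alpha)$. The pull-back of $\varpi$ to $Y$ is a rational linear combination of forms $\dlog f\wedge\dlog f'$ with $f,f'\in\CC(Y)^\times$. Consequently it is logarithmic, and so is $\omega$.
\end{prop}

This is proved in Appendix \ref{appB}.

\subsection{Twisted character varieties}
For a primitive $h$th root of unity $\zeta$, let
\[
\XX^\zeta_{g,h}=\Big\{(A_1,B_1,\dots,A_g,B_g)\in\Gl_h^{2g}\ \Big|\ \prod_jA_jB_jA_j^{-1}B_j^{-1}=\zeta\Big\}\Big/\operatorname{PGL}_h\,.
\]
The action is free. The quotient is smooth and connected of dimension $h^2(2g-2)+2$, except that it is empty for $g=0$, $h>1$ \cite{HRV}. For $h=1$ it is the torus $(\CC^\times)^{2g}$.

Given a variety $Y$, a class $\eta\in H^2(Y,\CC)$ and an even integer $d$, we say that $(Y,\eta)$ has the \emph{Lefschetz property with centre $d$} if $H^*_c(Y)$ is of Hodge--Tate type and
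\begin{equation}\label{lef}
\eta^k:\ \Gr^W_{d-2k}H^j_c(Y,\CC)\longrightarrow\Gr^W_{d+2k}H_c^{j+2k}(Y,\CC)
\end{equation}
is an isomorphism for all $j$ and all $k\ge0$. Mellit \cite{Me} proved that $\XX=\XX^\zeta_{g,h}$ has this property, with centre $\dim\XX$, for the class of its standard symplectic form. We need a slight extension.

\begin{lem}\label{anyform}
If $\eta$ is the class of any non-degenerate logarithmic $2$-form on $\XX$, then $(\XX,\eta)$ has the Lefschetz property with centre $\dim\XX$.
\end{lem}

\begin{proof}
Let $\mathbb T=(\CC^\times)^{2g}$ act by scaling the matrices. The quotient $\XX/\mathbb T$ is affine, of dimension $2r$ say, and $H^*(\XX)=H^*(\XX/\mathbb T)\otimes H^*(\mathbb T)$ as rings and as mixed Hodge structures \cite[Section 2.2]{HRV}. By Markman's theorem \cite{Ma}, see \cite[Section 4.1]{HRV}, $H^1(\XX/\mathbb T)=0$ and $H^2(\XX/\mathbb T)$ is spanned by one class $\gamma$. So every class in $H^2(\XX)$ has the form $c\gamma+\xi$ with $\xi\in\Lambda^2H^1(\mathbb T)$.

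Since $\gamma^{r+1}=0$, the power $(c\gamma+\xi)^{r+g}$ is a multiple of $c^r\gamma^r\xi^g$. If it is nonzero, then $\xi$ is non-degenerate, and $c\ne0$ unless $r=0$. Any two classes with nonzero $(r+g)$th power therefore differ by a scalar and a linear automorphism of $H^1(\mathbb T)$. By Poincar\'e duality, the Lefschetz property holds for both or for neither. Mellit's class has nonzero $(r+g)$th power by \eqref{lef}. So does $\eta$, because a nonzero logarithmic form has a nonzero class.
\end{proof}

\section{Flags and moves}\label{moves}

\subsection{States and words}
Fix two finite collections of nonzero vector spaces, called the \emph{upper} and \emph{lower sheets}. Let $\bG$ be the product of their general linear groups. The \emph{pieces} of a flag $0=F_0\subsetneq F_1\subsetneq\dots\subsetneq F_r=V$ are the quotients $F_j/F_{j-1}$, listed in order of increasing $j$. The flag is \emph{trivial} if $r=1$.

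A \emph{state} consists of a flag in every sheet, a bijection between the pieces of the upper flags and those of the lower flags, and an isomorphism $\phi:W\to\phi W$ from each upper piece to its partner. The \emph{type} of a state records the dimensions and the bijection. We consider five kinds of \emph{moves} from one state to another.

\begin{itemize}
\item[(S)] \emph{Splitting.} Choose a subspace $W_1$ of given dimension in an upper piece $W$. Refine the upper flag by $W_1$ and the lower flag by $\phi W_1$, and take the isomorphisms induced by $\phi$.
\item[(M)] \emph{Merging.} This is the reverse of (S). Suppose that consecutive upper pieces $W_1,W_2$ have consecutive partners, in the same order. Delete the intermediate term from both flags, and choose an isomorphism of the merged pieces that induces the two given ones.
\item[(X)] \emph{Crossing.} Let $W_1=F_j/F_{j-1}$ and $W_2=F_{j+1}/F_j$ be consecutive pieces of any sheet. Replace $F_j$ by a subspace $F_j'$ such that $F_j'/F_{j-1}$ is a complement of $W_1$ in $F_{j+1}/F_{j-1}$. The new pieces are canonically $W_2,W_1$, and they keep their partners and isomorphisms.
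\item[(Y)] \emph{Saddle.} Choose an isomorphism $\psi:W_2\to W_1$ between two distinct upper pieces. Exchange their partners, using $\phi\psi$ on $W_2$ and $\phi\psi^{-1}$ on $W_1$.
\item[(T)] \emph{Twist.} Multiply $\phi$ on one piece by a given nonzero scalar.
\end{itemize}
These moves are symmetric under exchanging upper and lower sheets and inverting $\phi$. In our constructions some pieces may happen to be zero; such pieces, and the moves involving them, are to be omitted.

Fix the discrete data of a move $m$, namely its kind, the pieces involved, the dimensions and the scalar. Then the possible choices form a smooth variety, whose dimension we denote by $|m|$. A \emph{word} $w=(m_1,\dots,m_N)$ is a sequence of such data that starts and ends at the same type. Let $Z(w)$ be the $\bG$-variety of sequences of states $s_0,\dots,s_N$ such that $s_t$ is obtained from $s_{t-1}$ by $m_t$, and $s_N=s_0$. It does not change if $w$ is rotated cyclically. We put
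\[
v(w)=\sum_t|m_t|-\dim\bG\,.
\]

\subsection{Cutting a sheet}
Let $V$ be an upper sheet and $E\subset V$ a proper nonzero subspace, with stabiliser $\bP\subset\bG$. The case of a lower sheet is symmetric. We form a new collection of sheets by replacing $V$ with the two upper sheets $E$ and $V/E$. Its group is $\bP/\bU$, where $\bU$ is the unipotent radical of $\bP$.

Let $s$ be a state. For a piece $W=F_j/F_{j-1}$ of $V$, let $W_E\subset W$ be the image of $E\cap F_j$. For a piece of any other upper sheet, put $W_E=0$. The numbers $\dim W_E$ form the \emph{position} of $s$. States of a given type and position make up a single $\bP$-orbit.

We associate with $s$ a state $\bar s$ of the new collection. The sheets $E$ and $V/E$ carry the induced flags, whose pieces are the $W_E$ and the $W/W_E$ respectively. Each lower piece $\phi W$ is refined by the subspace $\phi W_E$, and the isomorphisms are induced by $\phi$. Finally, if $W_1,\dots,W_r$ are the pieces of $V$, we set
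\[
\kappa(s)=\sum_{j<l}\dim(W_j)_E\cdot\dim\big(W_l/(W_l)_E\big)\,.
\]
This number depends only on the type and position of $s$.

\begin{lem}\label{key}
Fix the type and position of $s$, and a move $m$. The states $s'$ obtained from $s$ by $m$ are stratified by the value of at most one rank. On each stratum $\tau$ the position of $s'$ is constant, and there is a sequence of moves $m_\tau$ with the following properties.
\begin{enumerate}
\item Each $s'\in\tau$ determines, $\bP$-equivariantly in $(s,s')$, a sequence of states from $\bar s$ to $\overline{s'}$ that follows $m_\tau$. The resulting map from $\tau$ to the variety of all sequences starting at $\bar s$ and following $m_\tau$ is an affine bundle.
\item If $e_\tau$ is the rank of this bundle and $c_\tau$ is the codimension of $\tau$, then $c_\tau-e_\tau=\kappa(s')-\kappa(s)$.
\end{enumerate}
\end{lem}

The five cases are checked in Appendix \ref{appA}. Counting dimensions in (1) shows that the dimensions of the moves in $m_\tau$ add up to $|m|-c_\tau-e_\tau$.

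\begin{prop}\label{cut}
Suppose that in the initial type of $w$ the flag in $V$ has a term of dimension $\dim E$. Let $Z^E\subset Z(w)$ be the subvariety on which this term of $s_0$ equals $E$, so that $Z(w)=\bG\times^{\bP}Z^E$. Then $Z^E$ has a stratification by $\bP$-invariant subvarieties $Z_\tau$, with $\bP$-equivariant towers $Z_\tau\to Z(w_\tau)$ for some words $w_\tau$ on the new collection of sheets. The rank $n_\tau$ of the tower satisfies
\begin{equation}\label{bal}
v(w)-v(w_\tau)=2(n_\tau-\dim\bU)\,.
\end{equation}
\end{prop}

\begin{proof}
Call a state of the initial type \emph{adapted} if $E$ is a term of its flag in $V$. This is a condition on its position. For an adapted state each $W_E$ is $0$ or $W$, so no lower piece gets refined. Hence $s\mapsto\bar s$ is an isomorphism from the variety of adapted states onto the variety of all states of the corresponding new type.

Consider all sequences $s_0,\dots,s_N$ following $w$ with $s_0$ adapted, without requiring $s_N=s_0$. Stratify them by applying Lemma \ref{key} to $m_1,\dots,m_N$ in turn, and keep the strata $\tau=(\tau_1,\dots,\tau_N)$ on which $s_N$ is adapted. For such $\tau$, the concatenation $w_\tau$ of the sequences $m_{\tau_t}$ is a word. By part (1) of the lemma and induction on the number of moves, the stratum is a tower of rank $n_\tau=\sum_te_{\tau_t}$ over the variety of all sequences following $w_\tau$. Since $s_0$ and $s_N$ are both adapted, the condition $s_N=s_0$ is equivalent to $\bar s_N=\bar s_0$. Restricting to $Z(w_\tau)$ gives the required tower.

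As $\kappa(s_N)=\kappa(s_0)$, part (2) gives $\sum_tc_{\tau_t}=n_\tau$. So the total dimension of the moves drops by $2n_\tau$, while the dimension of the group drops by $2\dim\bU$. This proves \eqref{bal}.
\end{proof}

Call a word \emph{flat} if all flags in all its types are trivial.

\begin{prop}\label{euclid}
For any word $w$ there is a stratification $Z(w)=\bigsqcup_\sigma\bG\times^{\bP_\sigma}Z_\sigma$ with the following properties. Each $\bP_\sigma\subset\bG$ is a parabolic subgroup, with unipotent radical $\bU_\sigma$. There is a flat word $w_\sigma$ with group $\bP_\sigma/\bU_\sigma$, whose sheets are the pieces of the flags defining $\bP_\sigma$. There is a $\bP_\sigma$-equivariant tower $Z_\sigma\to Z(w_\sigma)$, whose rank $n_\sigma$ satisfies $v(w)-v(w_\sigma)=2(n_\sigma-\dim\bU_\sigma)$.
\end{prop}

\begin{proof}
If $w$ is not flat, rotate it so that its initial type has a nontrivial flag, and apply Proposition \ref{cut}. Then do the same with each $w_\tau$, pulling back strata and parabolic subgroups. Every cut increases the number of sheets and preserves their total dimension, so the process stops. The relations \eqref{bal} add up.
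\end{proof}

\subsection{Flat words}\label{flat}
A flat word involves only saddles and twists, and it defines a closed oriented surface $\Sigma$. Take a copy of the northern hemisphere for each upper sheet and a copy of the southern hemisphere for each lower sheet. Mark $N$ points on the equator, one for each move. Along the arc between the $t$th and $(t+1)$th points, glue the hemispheres according to the bijection of the $t$th type. This gives a cover $\Sigma\to S^2$ with one simple branch point for each saddle.

A point of $Z(w)$ is the same as a local system on $\Sigma$ with the twist points removed, trivialised on each hemisphere and having the prescribed scalar monodromies. Indeed, the maps $\phi$ are the transition functions, and the formulas in (Y) say precisely that the monodromy around the branch point is trivial.

Suppose that $\Sigma$ is connected, of genus $g$. Then all sheets have the same dimension $h$. Let $\zeta$ be the product of the scalars in the twists. Choosing standard generators of $\pi_1(\Sigma)$, suitably oriented, we obtain
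\begin{equation}\label{flatZ}
Z(w)\cong\bG\times^{\Gl_h}\Big\{(A_j,B_j)\in\Gl_h^{2g}\ \Big|\ \prod_jA_jB_jA_j^{-1}B_j^{-1}=\zeta\Big\}\,.
\end{equation}
The Euler characteristic of $\Sigma$ is the number of sheets minus the number of saddles, so
\begin{equation}\label{flatv}
v(w)=h^2(2g-2)\,.
\end{equation}

\section{Arbitrary quivers}\label{quivers}

\subsection{From quivers to words}\label{toword}
We first remove the loops. Given a loop $a$ at $i$, add a vertex $i'$ with $\alpha_{i'}=\alpha_i$ and $q_{i'}=1$. Replace $a$ by two consecutive arrows $a'<a''$ from $i$ to $i'$. Put $a''$ in $S$, and put $a'$ in $S$ if $a$ was there. Use $X_{a''}$ to identify $\VV_{i'}$ with $\VV_i$. The relation at $i'$ then reads $1+X_{a''^*}=(1+X_{a'^*}X_{a'})^{-1}$, and the relation at $i$ becomes the original one. This changes neither the category of representations under consideration nor the number $d$. So we may assume that $Q$ has no loops.

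Take upper sheets $V_i^+=\VV_i$ and lower sheets $V_i^-\cong\VV_i$, and put
\[
\widehat R=R\times\prod_{i\in I}\Iso(V_i^+,V_i^-)\,.
\]
The group $\bG=\prod_i\Gl(V_i^+)\times\Gl(V_i^-)$ acts on $\widehat R$. The stabiliser of a point is the automorphism group of the corresponding module. Under \eqref{ass}, $\widehat R\to\MM$ is a principal $\bG/\CC^\times$-bundle. Stratify $\widehat R$ by the ranks $\mathbf r=(r_a)_{a\in Q}$ of the maps $X_a$, and denote the strata by $\widehat R_{\mathbf r}$.

\begin{lem}\label{start}
For each $\mathbf r$ there is a word $w_{\mathbf r}$ and a $\bG$-equivariant affine bundle $\widehat R_{\mathbf r}\to Z(w_{\mathbf r})$. Its rank is $n_{\mathbf r}=\sum_{a\in Q}(\alpha_{t(a)}-r_a)(\alpha_{h(a)}-r_a)$, and $v(w_{\mathbf r})=d-2-2n_{\mathbf r}$.
\end{lem}

\begin{proof}
Let $a:i\to j$ be an arrow of $Q$. Write $x=X_a$, $y=X_{a^*}$, $A=1+xy$ and $B=1+yx$. Fix $x$ of rank $r$, and let $\bar x:V_j^+/\ker x\to\im x$ be the induced isomorphism. Then $A$ preserves $\im x$ and is the identity on $V_i^+/\im x$, while $B$ is the identity on $\ker x$. The induced maps $\bar A$ on $\im x$ and $\bar B$ on $V^+_j/\ker x$ satisfy $\bar A\bar x=\bar x\bar B$. Writing $y$ in block form, we see that every invertible pair $(A,B)$ with these properties occurs, and that it determines $y$ up to $\Hom(V_i^+/\im x,\ker x)$.

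Now start from a state with trivial flags and isomorphisms $\phi_k:V_k^+\to V_k^-$, and perform six moves. Split $V_i^+$ by $\im x$, and split $V_j^+$ by $\ker x$. Apply to the pieces $\im x$ and $V_j^+/\ker x$ the saddle with $\psi=\bar x$, and then the saddle with $\psi=\bar A^{-1}\bar x$. After this the original partners are restored, with isomorphisms $\phi_i\bar A$ and $\phi_j\bar B^{-1}$. Finally, merge twice, so as to get $\phi_iA$ and $\phi_jB^{-1}$. The choices in these six moves correspond bijectively to the triples $(x,A,B)$ above. Their total dimension is $2\alpha_i\alpha_j-2(\alpha_i-r)(\alpha_j-r)$.

Let $w_{\mathbf r}$ consist of these moves for all $a\in Q$ in their order, followed by the twist of each $V_i^+$ by $q_i^{-1}$. The condition $s_N=s_0$ is exactly \eqref{rel}, and the lemma follows.
\end{proof}

\subsection{The decomposition}

\begin{thm}\label{main}
Let $Q$ be any quiver, and assume \eqref{ass}. Then $\MM$ has a stratification by smooth connected subvarieties $\MM_\sigma$, together with surjective smooth morphisms
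\[
\pi_\sigma:\ \MM_\sigma\longrightarrow\XX_\sigma=\XX^{\zeta_\sigma}_{g_\sigma,h_\sigma}\,,
\]
such that the following hold.
\begin{enumerate}
\item The rank $h_\sigma$ divides $\alpha_i$ for all $i\in I$.
\item The map $\pi_\sigma$ is a homotopy equivalence. Its fibres are contractible, and their dimension $b_\sigma$ equals the codimension of $\MM_\sigma$ in $\MM$.
\item We have $\omega|_{\MM_\sigma}=\pi_\sigma^*\omega_\sigma$ for a non-degenerate logarithmic $2$-form $\omega_\sigma$ on $\XX_\sigma$.
\end{enumerate}
In particular, each component of $\MM$ contains exactly one open stratum, and this stratum is isomorphic to a twisted character variety.
\end{thm}

\begin{proof}
Apply Proposition \ref{euclid} to each word $w_{\mathbf r}$, pull back to $\widehat R_{\mathbf r}$, and discard the empty strata. We obtain a stratification
\begin{equation}\label{strat}
\widehat R=\bigsqcup_\sigma\bG\times^{\bP_\sigma}\widehat R_\sigma\,,
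\end{equation}
flat words $w_\sigma$, and $\bP_\sigma$-equivariant towers $\rho_\sigma:\widehat R_\sigma\to Z(w_\sigma)$. Let $b_\sigma$ be the rank of $\rho_\sigma$ minus $\dim\bU_\sigma$. Then
\begin{equation}\label{total}
d-2-v(w_\sigma)=2b_\sigma\,.
\end{equation}

We claim that no point $z\in Z(w_\sigma)$ is fixed by a non-scalar torus in $\bP_\sigma/\bU_\sigma$. Indeed, such a torus lifts to a Levi subgroup of $\bP_\sigma$, and so acts on the fibre $\rho_\sigma^{-1}(z)$. This fibre is contractible, so the fixed locus has Euler characteristic $1$ and is non-empty. A fixed point is a module with a non-scalar automorphism, which contradicts \eqref{ass}.

It follows that the surface $\Sigma$ of $w_\sigma$ is connected, since otherwise one could rescale the sheets of each component separately. Let $g,h,\zeta$ be as in Section \ref{flat}. Each $V_i^+$ has been cut into sheets of dimension $h$, which proves (1). Taking determinants in \eqref{flatZ} gives $\zeta^h=1$. Suppose that $\zeta$ has order $h'<h$. Then the equation in \eqref{flatZ} has a solution of size $h'$: take clock and shift matrices if $g\ge1$, and note that $\zeta=1$ if $g=0$. A direct sum of $h/h'$ copies of this solution contradicts the claim. Hence $\zeta$ is primitive, and $Z(w_\sigma)$ is a principal bundle over $\XX_\sigma=\XX^\zeta_{g,h}$ for the group $(\bP_\sigma/\bU_\sigma)/\CC^\times$.

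In particular, $Z(w_\sigma)$ and $\widehat R_\sigma$ are smooth and connected. Let $\MM_\sigma\subset\MM$ be the image of $\widehat R_\sigma$. By \eqref{strat}, $\widehat R_\sigma\to\MM_\sigma$ is a principal $\bP_\sigma/\CC^\times$-bundle. So $\rho_\sigma$ descends to a smooth surjection $\pi_\sigma:\MM_\sigma\to\XX_\sigma$. Its fibres are free quotients of the fibres of $\rho_\sigma$ by $\bU_\sigma$, so they are contractible of dimension $b_\sigma$. The total spaces of the two principal bundles are homotopy equivalent via $\rho_\sigma$, and so are their structure groups. Therefore $\pi_\sigma$ is a homotopy equivalence. By \eqref{flatv} and \eqref{total},
\[
\dim\XX_\sigma=v(w_\sigma)+2=d-2b_\sigma\,,\qquad\dim\MM_\sigma=d-b_\sigma\,,
\]
which proves (2).

By Proposition \ref{log}, the form $\omega|_{\MM_\sigma}$ is logarithmic. Since $\pi_\sigma$ is a homotopy equivalence, this form is the pull-back of a logarithmic form $\omega_\sigma$. The restriction of a symplectic form to a submanifold of codimension $b_\sigma$ has rank at least $d-2b_\sigma=\dim\XX_\sigma$. So $\omega_\sigma$ is non-degenerate, which proves (3).

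Finally, if $b_\sigma=0$, then $\pi_\sigma$ is \'etale and bijective, hence an isomorphism.
\end{proof}

\subsection{Darboux coordinates}
Let $T$ be a torus with character lattice $\Gamma$, and write $x^\gamma$ for the character $\gamma\in\Gamma$. Suppose $T$ carries a non-degenerate invariant $2$-form $\omega\in\Lambda^2\Gamma\otimes\Q$. For nonzero $\nu\in\Hom(\Gamma,\Z)$, let $\gamma_\nu\in\Gamma$ be the primitive vector on the ray through $\iota_\nu\omega$; it satisfies $\nu(\gamma_\nu)=0$. For $c\in\CC^\times$, the \emph{mutation} $T_{\nu,c}$ is the torus with the same function field as $T$ and with characters
\begin{equation}\label{mut}
x^\gamma\,(x^{\gamma_\nu}-c)^{-\nu(\gamma)}\,,\qquad\gamma\in\Gamma\,.
\end{equation}
The form $\omega$ is invariant on $T_{\nu,c}$ as well. These are the cluster mutations of \cite{GHK}, with coefficients.

\begin{thm}\label{cluster}
Assume \eqref{ass}, and let $\alpha$ be indivisible. Let $\MM^\circ$ be a component of $\MM$.
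\begin{enumerate}
\item There is an open subset $T\cong(\CC^\times)^d$ of $\MM^\circ$, with coordinates $x_i,p_i$ in which
\[
\omega=\sum_{i=1}^{d/2}\lambda_i\,\dlog x_i\wedge\dlog p_i\,,\qquad\lambda_i\in\Q^\times\,.
\]
In particular, $\MM^\circ$ is rational.
\item There are finitely many mutations $T_1,\dots,T_l$ of $T$ which are open subsets of $\MM^\circ$ and which, together with $T$, cover $\MM^\circ$ up to codimension two. Hence
\[
\mathcal O(\MM^\circ)=\mathcal O(T)\cap\mathcal O(T_1)\cap\dots\cap\mathcal O(T_l)\,.
\]
\end{enumerate}
\end{thm}

\begin{proof}
(1) In Theorem \ref{main} all $h_\sigma$ equal $1$. So the open stratum of $\MM^\circ$ is a torus $T$, and $\omega|_T$ is logarithmic, hence invariant. Choose a smooth variety $Y$ with a dominant morphism to $T$ that lifts to $R$. By Proposition \ref{log}, after shrinking $Y$ the class of $\omega/(2\pi i)^2$ in $H^2(Y)$ is rational. The map $H^2(T)\to H^2(Y)$ is injective, because $H^2(T)$ is spanned by logarithmic forms. So $\omega$ has rational coefficients, and it remains to use the normal form of an alternating form on a lattice.

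(2) This is deduced from (1) along the lines of \cite[Section 3]{HK}; we give the argument. Let $D$ be a prime divisor in $\MM^\circ\setminus T$, and put $\nu(\gamma)=\operatorname{ord}_Dx^\gamma$. If $\nu$ were zero, the generic point of $D$ would map to $T$, contradicting separatedness. So $\nu\neq0$. Choose a basis $z_1,\dots,z_d$ of characters such that $z_1$ has order $k>0$ along $D$, the other $z_j$ have order $0$, and $z_2=x^{\gamma_\nu}$. Then
\[
\omega=\lambda\dlog z_1\wedge\dlog z_2+\omega'\,,
\]
where $\lambda\ne0$ and $\omega'$ involves only $z_2,\dots,z_d$. Since $\omega$ has no residue along $D$, the function $z_2$ is equal to a constant $c\neq0$ on $D$.

The form $\Omega=\bigwedge_j\dlog z_j$ is proportional to $\omega^{d/2}$, so it is regular and nonzero along $D$. On the other hand,
\[
\Omega=\frac{z_2-c}{z_2}\,\dlog z_1\wedge\dlog(z_2-c)\wedge\dlog z_3\wedge\dots\wedge\dlog z_d\,,
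\]
and a wedge product of logarithmic differentials has at most a simple pole. Therefore $z_2-c$ vanishes to order exactly one along $D$.

It follows that the characters \eqref{mut} of $T'=T_{\nu,c}$ are units along $D$. As $\Omega$ is also the invariant volume form of $T'$, the birational map $\MM^\circ\dashrightarrow T'$ is \'etale at the generic point of $D$. So it is a local isomorphism there, and it takes $D$ to the divisor $\{z_2=c\}$. Away from that divisor, $T'$ is an open subset of $T$. Thus every regular function on $\MM^\circ$ is regular on $T'$. Since $\MM^\circ$ is affine, we get a birational morphism $T'\to\MM^\circ$. It preserves $\omega$, so it is \'etale, hence an open embedding. Its image meets $D$. Doing this for every $D$ proves (2).
\end{proof}

In particular, $\MM^\circ$ is a smooth affine log Calabi--Yau variety containing a dense torus, with volume form $\omega^{d/2}$. So the mirror construction of Keel and Yu \cite{KY} applies to it.

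Rationality does not require generic parameters.

\begin{prop}\label{anyq}
Let $q$ be arbitrary and $\alpha$ indivisible. Then every component $\MM'$ of the variety of simple $\Lambda^q$-modules of dimension $\alpha$ is birational to a torus, in such a way that $\omega$ becomes an invariant form.
\end{prop}

\begin{proof}
The stratification \eqref{strat} and the towers $\rho_\sigma$ were constructed without using \eqref{ass}. Choose $\sigma$ and a smooth irreducible subvariety $Z'\subset Z(w_\sigma)$ such that $R'=\rho_\sigma^{-1}(Z')$ dominates $\MM'$. By Proposition \ref{log}, the pull-back of $\varpi$ to $R'$ is logarithmic, so it comes from $Z'$. Since $\omega$ is non-degenerate, the rational map $R'\dashrightarrow\MM'$ contracts a general fibre of $\rho_\sigma$ to a point. The orbit of a simple module is closed, so this whole fibre lies in one orbit.

The fixed point argument in the proof of Theorem \ref{main} applies to this fibre. It shows that the surface of $w_\sigma$ is connected, and hence that $h=1$. By \eqref{flatZ}, $Z(w_\sigma)$ is then smooth and irreducible, with a torus $T$ as its quotient, so we may take $Z'=Z(w_\sigma)$. By \eqref{strat}, two points of $\widehat R_\sigma$ give isomorphic modules exactly when they are conjugate under $\bP_\sigma$. Therefore the maps from $\widehat R_\sigma$ to $T$ and to $\MM'$ have the same general fibres, and $T$ is birational to $\MM'$. The form on $T$ is logarithmic because its pull-back to $\widehat R_\sigma$ is.
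\end{proof}

\section{Cohomology and further links}\label{final}

\subsection{The curious hard Lefschetz theorem}

\begin{thm}\label{chl}
Let $Q$ and $\alpha$ be arbitrary, and assume \eqref{ass}. Then the cohomology of $\MM$ is of Hodge--Tate type, and for all $j$ and all $k\ge0$ the map
\[
[\omega]^k:\ \Gr^W_{d-2k}H^j_c(\MM,\CC)\longrightarrow\Gr^W_{d+2k}H_c^{j+2k}(\MM,\CC)
\]
is an isomorphism.
\end{thm}

\begin{proof}
By Theorem \ref{main} and Poincar\'e duality,
\[
H^j_c(\MM_\sigma)\cong H_c^{j-2b_\sigma}(\XX_\sigma)(-b_\sigma)\,,
\]
and $[\omega]$ acts on the right-hand side as $[\omega_\sigma]$. By Lemma \ref{anyform}, the pair $(\MM_\sigma,[\omega])$ has the Lefschetz property with centre $\dim\XX_\sigma+2b_\sigma=d$. This centre is the same for all strata.

Now add the strata one at a time, and use the long exact sequence of a closed subvariety and its complement. It is a sequence of mixed Hodge structures, and it commutes with $[\omega]$. The functor $\Gr^W$ is exact, so the five lemma completes the induction.
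\end{proof}

For indivisible $\alpha$, Theorem \ref{main} also shows that the $E$-polynomial of $\MM$ is
\[
E(\MM;u)=\sum_\sigma u^{b_\sigma}(u-1)^{d-2b_\sigma}\,.
\]
Thus $u^{-d/2}E(\MM;u)$ is a polynomial in $(u-1)^2/u$ with non-negative integer coefficients, which count the strata of each genus. For character varieties, expansions of this kind are studied in \cite{SXY}.

\subsection{Character varieties}
Consider a surface of genus $g$ with $k\geq1$ punctures. Fix semisimple conjugacy classes in $\Gl_n$ that are generic in the sense of \cite{HLV1}, and let $\mu=(\mu^i_j)$ be the multiplicities of their eigenvalues. The corresponding character variety $\MM_\mu$ is one of the varieties of Section \ref{mqv}, and it satisfies \eqref{ass} if it is non-empty. The quiver is a star with $k$ legs and with $g$ loops at the centre, and $S$ is the set of loops; see \cite[Section 8]{CBS} and \cite[Section 3]{ST}. The greatest common divisor $m$ of the $\alpha_i$ equals that of the $\mu^i_j$. By \cite{HLV2}, $\MM_\mu$ is connected, and it is non-empty exactly when $\alpha$ is a root.

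\begin{cor}\label{char}
A non-empty generic character variety $\MM_\mu$ contains a dense open subset isomorphic to $\XX^\zeta_{g',m}$, where $m^2(2g'-2)+2=\dim\MM_\mu$ and $\zeta$ is a primitive $m$th root of unity. If the multiplicities $\mu^i_j$ are coprime, then $\MM_\mu$ is a rational cluster variety.
\end{cor}

\begin{proof}
The case $m=1$ is Theorem \ref{cluster}. Let $m>1$ and $\alpha=m\alpha'$. Since $\alpha$ is a root, $\alpha'$ is an imaginary root. So a generic character variety of type $\mu/m$ is non-empty and has positive dimension. Its open stratum comes from a flat word with $h=1$ and with a connected surface of genus $g'\ge1$.

Multiply all dimensions in the construction of this word by $m$. The choices made in Proposition \ref{euclid} can be fixed so that they are unaffected by this scaling. We obtain one of the flat words $w_\sigma$ for $\MM_\mu$, with the same surface, with $h=m$ and with $b_\sigma=0$.

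The twists in $w_\sigma$ come from the $q_i$ and from the signs in Lemma \ref{key}. So $\zeta=\pm\prod_iq_i^{-\alpha'_i}$, with a sign that does not depend on $m$ or $q$. For type $\mu/m$ both $\zeta$ and this product equal $1$, so the sign is $+$. Hence $\zeta^m=\prod_iq_i^{-\alpha_i}=1$, and $Z(w_\sigma)$ is non-empty because $g'\ge1$. The stratum $\MM_\sigma$ is therefore open and non-empty, and it is dense because $\MM_\mu$ is connected.
\end{proof}

\subsection{Calogero--Moser spaces}
Theorem \ref{cluster} applies to the spaces $\mathcal C_{n,q}(m)$ and $\mathcal C^0_{n,q}(m)$ of \cite{CF}, which are connected by \cite{BEF}. It applies equally to their spin versions \cite{CF2}, and to all other dimension vectors and framings. The coordinates of \cite{CF} are defined up to permutation, whereas those of Theorem \ref{cluster} are regular functions on an open subset.

For $n=1$ the two constructions agree. The open stratum of $\mathcal C_{1,q}(m)$ is the torus on which all the cyclic arrows $X_s$ are nonzero. In the notation of \cite[Section 4]{CF} its coordinates are $A=X_0\cdots X_{m-1}$ and $B$, with $1+X_sY_s=t_sB$. The remaining strata are the $m$ lines $X_s=0$, and the $s$th line is recovered by the mutation $A\mapsto A\,(B-t_s^{-1})^{-1}$. The generalised Ruijsenaars--Schneider Hamiltonian
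\[
H_{m,1}=A^{-1}\prod_{s=0}^{m-1}(B-t_s^{-1})
\]
is thus the cluster variable obtained from $A^{-1}$ by performing all $m$ mutations.

\begin{rem}
We have not addressed whether $\MM$ is connected for a general quiver, cf. \cite{Sh}. For this reason our results are stated for each component. Also, for divisible $\alpha$ we have identified the rank of the open stratum with $\gcd(\alpha)$ only in the case of character varieties.
\end{rem}

\appendix

\section{Calculations with the moves}\label{appA}

In this section we prove Lemma \ref{key}. The states of a given type and position form one $\bP$-orbit, and all the moves below are defined canonically. So we may fix $s$. For an upper piece $W_i$ we write
\[
E_i=(W_i)_E\,,\qquad D_i=W_i/E_i\,,\qquad e_i=\dim E_i\,,\qquad d_i=\dim D_i\,.
\]
In $\bar s$, the lower piece $\phi W_i$ is replaced by the two consecutive pieces $\phi E_i,\phi D_i$. We use the same letter for a piece and for its image under a crossing.

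\medskip\noindent\emph{Twist.} Twist both $W_E$ and $W/W_E$. Here $c_\tau=e_\tau=0$ and $\kappa$ does not change.

\medskip\noindent\emph{Splitting.} Let $W_1\subset W$ be the chosen subspace and $W_2=W/W_1$. Stratify by the dimension of $E_1=W_1\cap W_E$. The strata have codimension $c_\tau=e_1d_2$.

Split $W_E$ into $E_1,E_2$, and split $W/W_E$ into $D_1,D_2$. The lower pieces are now $\phi E_1,\phi E_2,\phi D_1,\phi D_2$. Cross the middle two, using as complement the image of $W_1$ in $(W_1+W_E)/E_1$. The result is $\overline{s'}$. The two subspaces and the complement are arbitrary, and they determine $W_1$. So $e_\tau=0$. The number $\kappa$ increases by $e_1d_2$, as required.

\medskip\noindent\emph{Merging.} Let $W_1,W_2$ be merged into $W$. There is a single stratum, so $c_\tau=0$. Choose a decomposition $W=E_1\oplus D_1\oplus E_2\oplus D_2$ with $W_1=E_1\oplus D_1$ and $W_E=E_1\oplus E_2$. The new isomorphism is $\phi_0(1+z)$, where $\phi_0$ is one fixed choice and $z\in\Hom(W_2,W_1)$ is arbitrary.

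The lower pieces of $\bar s$ are $\phi E_1,\phi D_1,\phi E_2,\phi D_2$. Cross the middle two, merge $E_1$ with $E_2$, and merge $D_1$ with $D_2$. The choices in these three moves are given by the blocks $E_2\to D_1$, $E_2\to E_1$ and $D_2\to D_1$ of $z$, respectively. The block $D_2\to E_1$ is forgotten. So $e_\tau=e_1d_2$, and $\kappa$ decreases by this number.

\medskip\noindent\emph{Crossing outside $V$.} A crossing in another upper sheet is left as it is. A crossing of $\phi W_1$ with $\phi W_2$ in a lower sheet is the same thing as four successive crossings, which carry $\phi E_2$ and then $\phi D_2$ past $\phi D_1$ and $\phi E_1$. The choices correspond bijectively, the four crossings recording the four blocks of a map $\phi W_2\to\phi W_1$. In both cases $c_\tau=e_\tau=0$ and $\kappa$ does not change.

\medskip\noindent\emph{Crossing in $V$.} Decompose the subquotient $W$ formed by $W_1,W_2$ as in the case of merging. The chosen complement is the graph of a map $z:W_2\to W_1$, with blocks
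\[
z_E:E_2\to E_1\,,\qquad\chi:E_2\to D_1\,,\qquad z_D:D_2\to D_1\,,\qquad z_0:D_2\to E_1\,.
\]
The map $\chi$ does not depend on the decomposition. Stratify by its rank, and put $K=\ker\chi$ and $J=\im\chi$. Then $c_\tau=\dim K\cdot\dim(D_1/J)$.

Let us write down the four affected upper pieces of $\overline{s'}$, with their isomorphisms before applying $\phi$. In the sheet $E$, the first piece is the graph of $z_E|_K$, and it projects onto $K$. The second is the quotient of $E_1\oplus E_2$ by this graph, with the map
\[
(u_1,u_2)\mapsto u_1-z_Eu_2-\chi u_2\in E_1\oplus J\,.
\]
In the sheet $V/E$, the first piece is the subspace of $D_1\oplus D_2$ consisting of the vectors $(\chi u+z_Du',u')$ with $u\in E_2$ and $u'\in D_2$. It is mapped to $W_2/K$ by
\[
(\chi u+z_Du',u')\mapsto(u\bmod K,\ u')\,.
\]
The second piece is the quotient, mapped to $D_1/J$ by $(u_1,u_2)\mapsto u_1-z_Du_2$.

This state is obtained from $\bar s$ by the following moves.
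\begin{enumerate}
\item Split $E_2$ by $K$, and split $D_1$ by $J$. The upper pieces are now $E_1,K,E_2/K$ in $E$, and $J,D_1/J,D_2$ in $V/E$.
\item Apply the saddle given by $\chi:E_2/K\to J$, and twist $E_2/K$ by $-1$.
\item Cross $E_1$ with $K$, and cross $D_1/J$ with $D_2$.
\item Merge $E_1$ with $E_2/K$, and merge $J$ with $D_2$. This is possible because their partners are the consecutive pieces $\phi E_1,\phi J$ and $\phi(E_2/K),\phi D_2$.
\end{enumerate}
The choices in (1) and (2) are equivalent to $\chi$. Those in (3) are equivalent to $z_E|_K$ and to $z_D$ modulo $J$. Those in (4) are equivalent to the remaining parts of $z_E$ and $z_D$. Only $z_0$ is forgotten, so $e_\tau=e_1d_2$.

The two crossing pieces contribute $e_1d_2$ to $\kappa(s)$, and $\dim K\cdot\dim(D_1/J)$ to $\kappa(s')$. Their combined contribution with any other piece is unchanged. So $\kappa(s')-\kappa(s)=c_\tau-e_\tau$.

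\medskip\noindent\emph{Saddle.} Identify $W_2$ with $W_1=W$ by means of $\psi$, and put
\[
A=E_1\cap E_2\,,\qquad B=E_1/A\,,\qquad C=E_2/A\,,\qquad D=W/(E_1+E_2)\,.
\]
Stratify by $\dim A$. The strata have codimension $c_\tau=\dim A\cdot\dim D$. Perform the following moves on $\bar s$.
\begin{enumerate}
\item Split $E_1$ into $A,B$ and $D_1$ into $C,D$. Split $E_2$ into $A,C$ and $D_2$ into $B,D$.
\item The lower space $\phi W_1$ now has pieces $A,B,C,D$, and $\phi W_2$ has pieces $A,C,B,D$. Cross the middle two in each.
\item Apply four saddles, one to the two copies of each of $A,B,C,D$.
\item Merge the four pairs of upper pieces created in (1), using the isomorphisms induced by $\phi\psi$ and $\phi\psi^{-1}$.
\end{enumerate}
The result is $\overline{s'}$. As in the case of splitting, the choices in (1) and (2) are equivalent to the subspaces $\psi E_2\subset W_1$ and $\psi^{-1}E_1\subset W_2$. Once these are given, $\psi$ ranges over a torsor for the stabiliser of the pair $E_1,E_2$ in $\Gl(W)$. This group has four diagonal blocks and five off-diagonal ones,
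\[
B\to A\,,\quad C\to A\,,\quad D\to B\,,\quad D\to C\,,\quad D\to A\,.
\]
The saddles record the diagonal blocks. The merges record the maps induced on $E_1$, $E_2$, $W/E_1$ and $W/E_2$, that is, the first four off-diagonal blocks. The fibres are cosets of $\Hom(D,A)$, so $e_\tau=c_\tau$. The upper flags, and hence $\kappa$, do not change. \qed

\section{The symplectic form}\label{appB}

In this section we prove Proposition \ref{log}. Let $F=\CC(Y)$, and let $L\subset\Omega^2_{F/\CC}$ be the $\Q$-span of the forms $\dlog f\wedge\dlog f'$.

\begin{lem}\label{beta}
There are maps $\beta:\Gl_n(F)\to\Omega^2_{F/\CC}/L$, for all $n$, that vanish on constant matrices and on upper and lower unitriangular matrices, and satisfy
\[
\beta(gg')=\beta(g)+\beta(g')+(g\,|\,g')\,,\qquad\beta(g\oplus g')=\beta(g)+\beta(g')\,.
\]
\end{lem}

\begin{proof}
One checks directly that $(g\,|\,g')$ is a group $2$-cocycle. So it defines a central extension of the stable group $\Sl(F)$ by $\Omega^2_{F/\CC}/L$. The cocycle vanishes on the unitriangular group for any ordering of the basis, and each Steinberg relation takes place in such a group. Hence the obvious lifts of the elementary matrices define a homomorphism from the Steinberg group to the extension.

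The group $K_2(F)$ is generated by symbols, which are commutators of lifts of diagonal matrices \cite[Section 9]{Mi}. On diagonal matrices the cocycle takes values in $L$. So the homomorphism kills $K_2(F)$ and gives a splitting $g\mapsto(g,\beta(g))$ over $\Sl(F)$. This $\beta$ satisfies the first identity and vanishes on unitriangular matrices. Since $(g\,|\,g')=0$ when either argument is constant, $\beta$ vanishes on $\Sl(\CC)$ and is invariant under conjugation by $\Sl(\CC)$.

For general $g$, put $\beta(g)=\beta\big((\det g)^{-1}\oplus g\big)$. This changes the cocycle only by an element of $L$, so the first identity still holds. The second follows from the first, using conjugation invariance and $(g\oplus1\,|\,1\oplus g')=0$.
\end{proof}

For $a\in Q$ let $x=X_a$, $y=X_{a^*}$, $A=1+xy$ and $B=1+yx$. Put $x'=A^{-1}x$ and $y'=yA^{-1}$. Then
\[
\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\y&1\end{pmatrix}=\begin{pmatrix}1&0\\y'&1\end{pmatrix}\begin{pmatrix}A&0\\0&B^{-1}\end{pmatrix}\begin{pmatrix}1&x'\\0&1\end{pmatrix}.
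\]
Applying $\beta$ to both sides gives, modulo $L$,
\[
\tr(dx\wedge dy)=\beta(A)+\beta(B^{-1})+\tr(B\,dy'A\wedge dx')\,.
\]
We have
\[
dy'=B^{-1}(dy-y\,dx\,y)A^{-1}\,,\qquad dx'=A^{-1}(dx-x\,dy\,x)B^{-1}\,.
\]
When the last trace is expanded, the terms with two copies of $dx$ or two copies of $dy$ vanish. Using $yA^{-1}x=1-B^{-1}$ and $xB^{-1}y=1-A^{-1}$ in the other two terms, we find
\[
\tr(B\,dy'A\wedge dx')=\tr(dx\wedge dy)-\tr(A^{-1}dx\wedge dy)+\tr(B^{-1}dy\wedge dx)\,.
\]
Therefore
\[
\beta(g_a)+\beta(g_{a^*})=\tr(A^{-1}dx\wedge dy)-\tr(B^{-1}dy\wedge dx)\,.
\]
Substituting this into \eqref{form} and using \eqref{rel}, we get, modulo $L$,
\[
2\varpi=\sum_{i\in I}\Big(\sum_{l=1}^k\beta(g_{a_l})+(g_{a_1}|\cdots|g_{a_k})\Big)=\sum_{i\in I}\beta(q_i)=0\,.
\]
This proves the first claim.

A form in $L$ has at most a logarithmic pole along every divisor of every smooth model of $F$. As the pull-back of $\varpi$ is regular on $Y$, it is logarithmic.

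For $\omega$, choose $Y$ to be generically finite over a component of the variety of simple modules, and such that the map lifts to $\Rep(\Lambda^q,\alpha)$. In characteristic zero, a finite extension of function fields is log \'etale at the generic points of divisors. So having a logarithmic pole along a divisor can be checked after such an extension, and $\omega$ is logarithmic. \qed

\end{document}
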